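\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\la}{\lambda}
\newcommand{\bla}{{\boldsymbol\lambda}}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cdet}{\operatorname{cdet}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}

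\begin{document}

\title[Completeness of the Bethe ansatz]
{Completeness of the Bethe Ansatz for\\ Tensor Powers of the Fock Space\\ of the General Linear Superalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tensor powers of the Fock space of bosonic and fermionic oscillators carry integrable spin chains with the non-compact symmetry $u(m,p|n,q)$. We prove that every joint eigenspace of the transfer matrices is a single irreducible module of the symmetry algebra. This holds for every length and every unitary twist, with no genericity assumption. For non-resonant chains, which include the homogeneous ones, the eigenspaces correspond bijectively to an explicit finite set of Fuchsian differential operators. For the untwisted homogeneous chain they also correspond bijectively to the solutions of a polynomial $Q$-system. In particular, the Bethe ansatz is complete for the one-loop dilatation operator of planar $\mathcal N=4$ super Yang--Mills theory.

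\vspace{.3cm}
\noindent{\bf Key words:} Lie superalgebra, unitarizable representations, Howe duality, Bethe ansatz.

\vspace{.3cm}
\noindent{\bf Mathematics Subject Classifications (2020)}: 17B10, 17B80, 82B23.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cF$ be the oscillator module of $gl_{m+p|n+q}$. It is a direct sum of unitarizable irreducible modules $\cF_c$, labelled by an integer charge, which in general have infinite dimension. Cheng, Lam and Zhang \cite{CLZ} decomposed the tensor powers of $\cF$ by means of Howe duality \cite{H}. According to their theorem, each multiplicity in $\cF_{c_1}\otimes\cdots\otimes\cF_{c_d}$ is a weight multiplicity of $gl_d$. These numbers are large, and the symmetry algebra cannot tell the copies of an irreducible module apart. In this paper we separate the copies by commuting operators and determine the joint spectrum.

The problem comes from conformal field theory. For $m=n=p=q=2$, the cyclically invariant vectors of $\cF_0^{\otimes d}$ are the single-trace operators of length $d$ in $\mathcal N=4$ super Yang--Mills theory. Beisert \cite{B} found the planar one-loop dilatation operator on this space. Beisert and Staudacher \cite{BS} recognized it as the Hamiltonian of an integrable chain and wrote down its Bethe equations. The use of these equations rests on the hypothesis of {\em completeness}: multiplets and suitably defined solutions should correspond one to one. Bethe equations have singular and spurious solutions, so even the formulation requires care. Marboe and Volin \cite{MV} replaced them by a polynomial $Q$-system and confirmed the expected number of solutions in many cases by computer.

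The unitarizable highest weight modules of $u(m,p|n)$ are now classified \cite{GV,GPRZ,S}, but completeness is understood mainly for finite dimensional modules. For chains of vector representations it was proved by Mukhin, Tarasov and Varchenko \cite{MTV4} for $gl_m$, and by Chernyak, Leurent and Volin \cite{CLV} for $gl_{m|n}$. For Gaudin models see \cite{FFR,R}, and \cite{IKR} for the trigonometric version. Cheong and Lam \cite{CL} treated the Gaudin model on tensor products of the $\cF_c$ and obtained a simple spectrum under a genericity assumption. The chain of \cite{BS} has infinite dimensional sites and coinciding evaluation points, and we know of no earlier proof of completeness for it.

Our main result is Theorem \ref{main}. For arbitrary $m,n,p,q$, arbitrary length and charges, and all unitary values of the twist and the evaluation points, the joint eigenspaces of the transfer matrices are irreducible modules of the symmetry algebra. Under an explicit non-resonance condition, satisfied by homogeneous chains, they are in bijection with the Fuchsian operators of order $d$ that have prescribed exponents at $0$ and $\infty$ and prescribed apparent singularities. Every solution of this system of equations is simple. Theorem \ref{Qsystem} converts the result into a statement about polynomial $Q$-functions, and Theorem \ref{energy} gives the momentum and the energy of each state. The latter formula needs no regularization for singular solutions.

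The proof transfers the problem to the finite dimensional member of the dual pair, where it no longer depends on $m,n,p,q$. Several ingredients come from earlier work. Dualities between integrable models for dual pairs appear in \cite{MTV3,HM,CL}, and the realization of Yangian modules as coinvariants is from \cite{KN}. For $sl_2$, Fuchsian forms of the Baxter equation go back to the study of reggeon chains, see \cite{FK}. The use of the socle of a complete intersection and of Whittaker coinvariants follows \cite{FFR,R}. What gives access to the homogeneous chain is the following observation. In the unitary range, the relevant weight space is a quotient of one cyclic module, and in the non-resonant case it is a direct summand, cut out by the exponents at infinity.

The paper is organized as follows. Section \ref{prelim} introduces the transfer matrices and the Gaudin operator. In Section \ref{duality} we identify the two and deduce diagonalizability. Section \ref{spectrum} determines the spectrum. Section \ref{bethe} derives the $Q$-system and the Bethe equations, and Section \ref{dilatation} treats the dilatation operator.

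\section{Transfer matrices and the Gaudin operator}\label{prelim}

This section fixes notation and collects the results quoted from the literature. We work over $\C$ and assume $d\ge2$.

\subsection{Preliminaries}
Let $\cF$ be the polynomial superalgebra in $m$ even variables $x$, $n$ odd variables $\eta$, $p$ even variables $y$ and $q$ odd variables $\zeta$. Index all these variables by a set $\mathbf I$. For $A\in\mathbf I$ let $(\xi_A,\pi_A)$ be
\[
(x,\pa_x),\qquad(\eta,\pa_\eta),\qquad(\pa_y,-y),\qquad(\pa_\zeta,\zeta),
\]
according to the type of $A$. The supercommutator of $\pi_A$ and $\xi_B$ is $\delta_{AB}$, and $E_{AB}\mapsto\xi_A\pi_B$ is an action of $\fg=gl_{m+p|n+q}$. On $\cF^{\otimes d}$ we mark the tensor factor by a superscript. The operators
\[
e_{ij}=\sum_A\xi^i_A\pi^j_A+(p-q)\delta_{ij}
\]
define an action of $gl_d$ commuting with $\fg$. A generalized partition of length $d$ is a non-increasing sequence $\la\in\Z^d$, and $V^\la$ is the irreducible $gl_d$-module of highest weight $\la$.

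\begin{thm}\cite[Theorem 3.3]{CLZ}\label{howe}
We have $\cF^{\otimes d}\cong\bigoplus_\la V^\la\otimes W^\la$, summed over the generalized partitions with $\la_{m+1}\le n$ and $\la_{d-p}\ge-q$. The $W^\la$ are pairwise non-isomorphic unitarizable irreducible $\fg$-modules.
\end{thm}

A condition whose index lies outside $\{1,\dots,d\}$ is void. For $c\in\Z^d$, the $gl_d$-weight space of weight $c$ is $\cH_c=\cF_{c_1}\otimes\cdots\otimes\cF_{c_d}$.

A {\em twist} consists of a partition $\mathbf I=\mathbf I_1\sqcup\cdots\sqcup\mathbf I_s$ and distinct non-zero numbers $z_1,\dots,z_s$. Let $\V$ be the natural $\fg$-module, and let $K$ act on the $\al$-th block of $\V^*$ by $z_\al^{-1}$. The symmetry algebra of the twisted chain is the centralizer
\[
\fg_K=\bigoplus_\al gl_{m_\al+p_\al|n_\al+q_\al}.
\]
The untwisted case is $s=1$, $z_1=1$. Each block has its own copy $e^\al_{ij}$ of $gl_d$. Theorem \ref{howe}, applied to each block, gives
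\begin{equation}\label{decomp}
\cH_c\cong\bigoplus_{\bla}V^\bla[c]\otimes W^\bla,\qquad
V^\bla=V^{\la^1}\otimes\cdots\otimes V^{\la^s}.
\end{equation}
Here $V^\bla[c]$ is a weight space for the diagonal $gl_d$, and $W^\bla$ is an irreducible $\fg_K$-module.

\subsection{The transfer matrices}
Fix $\theta\in\C^d$. Let $\Omega_j$ be the action of $\sum_{A,B}(-1)^{|B|}E_{AB}\otimes E_{BA}$ on $\V^*$ and the $j$-th factor of $\cF^{\otimes d}$. Put
\[
L_j(u)=1-\frac{\Omega_j}{u-\theta_j},\qquad T(u)=L_1(u)\cdots L_d(u).
\]
If $n=q=0$, then $L_j(u)_{AB}=\delta_{AB}+\xi^j_A\pi^j_B/(u-\theta_j)$. The {\em transfer matrices} are the supertraces over $(\V^*)^{\otimes k}$
\[
\cT_k(u)=\operatorname{str}\,A_k\,(KT(u))_{(1)}(KT(u-1))_{(2)}\cdots(KT(u-k+1))_{(k)},
\]
where $A_k$ is the normalized antisymmetrizer. Their coefficients generate the {\em Bethe algebra} $\cB$. With $\tau f(u)=f(u-1)\tau$ we form
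\[
\cD=\sum_{k\ge0}(-1)^k\cT_k(u)\tau^k,
\]
which is the Berezinian of $1-KT(u)\tau$ \cite{MR}. Throughout the paper we make the identifications
\[
\tau=z,\qquad u=z\pa,\qquad \pa=d/dz.
\]
A differential operator whose coefficients are regular at $z=0$, when written in terms of $u$, is thereby a power series in $\tau$.

The chain is called {\em unitary} if
\begin{equation}\label{unitary}
|z_\al|=1\ \text{ for all }\al,\qquad \operatorname{Re}\theta_j=c_j/2\ \text{ for all }j.
\end{equation}
It is {\em non-resonant} if no $\theta_i-\theta_j$ is a non-zero integer. The homogeneous chain, with all $c_j$ equal and $\theta_j=c_j/2$, is non-resonant. We set
\[
a(u)=\prod_j(u-\theta_j),\qquad b_c(u)=\prod_j(u-\theta_j+c_j).
\]

\subsection{Manin matrices}
A matrix $Z$ over an associative algebra is a Manin matrix if $[Z_{ij},Z_{kl}]=[Z_{kj},Z_{il}]$ for all indices. We use the following properties of its column determinant \cite{CFR,MR}.
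\begin{itemize}
\item[(M1)] It is alternating in the rows and in the columns.
\item[(M2)] If $Z=\left(\begin{smallmatrix}Z_1&Z_2\\Z_3&Z_4\end{smallmatrix}\right)$ and $Z_1$ is invertible, then $\cdet Z=\cdet Z_1\cdot\cdet(Z_4-Z_3Z_1^{-1}Z_2)$. The same holds with the two blocks interchanged.
\item[(M3)] We have $\cdet(1-Z)=\sum_k(-1)^k\tr A_kZ_{(1)}\cdots Z_{(k)}$. The product $Z_{(1)}\cdots Z_{(k)}$ preserves the symmetric tensors, and its traces on them sum to $\cdet(1-Z)^{-1}$, as formal series in $Z$.
\end{itemize}
If $n=q=0$, then $L_j(u)\tau$ and $KT(u)\tau$ are Manin matrices, so $\cD=\cdet(1-KT(u)\tau)$.

\subsection{The Gaudin operator}
Take one more copy $e^0_{ij}$ of $gl_d$, and put $z_0=0$. The matrix in the following definition is a Manin matrix:
\begin{equation}\label{gaudin}
\cE=z^d\cdet\Big(\delta_{ij}\pa+\sum_{\al=0}^s\frac{e^\al_{ji}}{z-z_\al}\Big)_{i,j=1}^d .
\end{equation}

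\begin{thm}\cite{T,MTV1,MTV2}\label{known}
The coefficients of $\cE$ commute with each other and with the diagonal $gl_d$. On a tensor product of $s+1$ finite dimensional irreducible modules with integral highest weights, all vector-valued solutions of $\cE\phi=0$ are rational functions.
\end{thm}

In \cite{MTV2} the second assertion is stated for polynomial modules and the generators $-e_{ji}$. Our version follows by dualizing and using this observation:
\begin{equation}\label{shift}
e^\al_{ij}\mapsto e^\al_{ij}+r\delta_{ij}\quad\text{replaces $\cE$ by}\quad(z-z_\al)^{-r}\cE\,(z-z_\al)^{r}.
\end{equation}

We also need the Capelli formula. On a module of highest weight $\mu$,
\begin{equation}\label{capelli}
z^d\cdet(\delta_{ij}\pa+e_{ji}/z)=\prod_j(z\pa+\mu_j-j+1).
\end{equation}
To see this, reverse the order of the columns by (M1) and apply the result to the highest weight vector.

Let $e^0$ act on the Verma module $M$ with highest weight $\mu_j=j-1-\theta_j$ and highest weight vector $v$. Let $\fn_-$ be the strictly lower triangular matrices, and let $\chi$ be the character of $\fn_-$ with $\chi(e_{j+1,j})=1$. For a $gl_d^{\oplus s}$-module $V$ and $\varepsilon\in\{0,1\}$, put
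\[
C_\varepsilon(V)=(M\otimes V)\big/\textstyle\sum_{X\in\fn_-}(X-\varepsilon\chi(X))(M\otimes V).
\]
As $M$ is free over $U(\fn_-)$, the map $w\mapsto v\otimes w$ identifies $V$ with $C_\varepsilon(V)$. The height of a weight $c$ is $\sum_j c_j(d+1-2j)/2$.

\begin{lem}\label{coinv}
Let $g\in U(gl_d)^{\otimes(s+1)}$ be invariant under the diagonal $gl_d$ and of degree at most $l$ in $e^0$. Then $g$ acts on $C_\varepsilon(V)=V$ as $g_0+\varepsilon g_1+\cdots+\varepsilon^lg_l$. Here $g_i\in U(gl_d)^{\otimes s}$ is independent of $V$, is polynomial in $\theta$, and raises the height by $i$. The element $g_0$ preserves weights.
\end{lem}
\begin{proof}
The vector $g(v\otimes w)$ is a sum of terms $X_1\cdots X_rv\otimes w'$ with negative root vectors $X_i$ and $r\le l$. Such a term is congruent to
\[
v\otimes(\varepsilon\chi(X_r)-X_r)\cdots(\varepsilon\chi(X_1)-X_1)w'.
\]
The character $\chi$ vanishes on non-simple root vectors, so each factor $\varepsilon$ raises the height by one.
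\end{proof}

Thus the coefficients of $\cE$ act on $V$ in two ways. Unless $C_1(V)$ is mentioned, we mean the action on $C_0(V)$. By \eqref{capelli},
\begin{equation}\label{limits}
\cE|_{z=0}=a(u),\qquad \cE|_{z=\infty}=b_c(u)\ \text{ on the weight space }V[c].
\end{equation}
For the second equality, note that $\cE|_{z=\infty}$ is the central element \eqref{capelli} of the diagonal $gl_d$, and it acts on $\fn_-$-coinvariants through the Harish-Chandra projection. Again by \eqref{capelli}, the exponents of $\cE$ at $z_\al$ on $V^\bla$ are the increasing integers
\begin{equation}\label{exponents}
r^\al_j=j-1-\la^\al_j,\qquad 1\le j\le d.
\end{equation}

\section{Howe duality for the Bethe algebra}\label{duality}

We now express the transfer matrices through the dual algebra $gl_d$. This will allow us to compute in whichever Fock space is most convenient.

\subsection{The duality}
\begin{thm}\label{dual}
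For all $\theta$ and all twists we have, on $\cF^{\otimes d}$,
\begin{equation}\label{dualeq}
a(u)\,\cD=\prod_\al(1-z/z_\al)^{p_\al-q_\al}\cdot\cE\cdot\prod_\al(1-z/z_\al)^{m_\al-n_\al}.
\end{equation}
In particular, $\cB$ is commutative, and it acts on the factors $V^\bla[c]$ in \eqref{decomp} as the algebra generated by the coefficients of $\cE$.
\end{thm}
\begin{proof}
Let $N_\al=m_\al+p_\al-n_\al-q_\al$ and $w=\prod_\al(1-z/z_\al)^{N_\al}$. Let $\tilde\cE$ be the operator \eqref{gaudin} formed with $\tilde e^\al_{ij}=\sum_{A\in\mathbf I_\al}\xi^i_A\pi^j_A$ for $\al\ge1$. By \eqref{shift} the assertion reads $a(u)\cD=\tilde\cE w$. In the first two steps we assume $n=q=0$.

{\em Step 1.} Define matrices by $G_{ij}=e^0_{ji}$, $\Xi_{Aj}=\xi^j_A$ and $\Pi_{iB}=\pi^i_B$, and consider
\[
Z=\begin{pmatrix}\pa+G/z&\Pi\\K\Xi&1-Kz\end{pmatrix}.
\]
This is a Manin matrix. Indeed, the upper left block is one, and the only other relations with a non-zero side are
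\[
[Z_{ij},Z_{AB}]=-K_A\delta_{ij}\delta_{AB}=[Z_{Aj},Z_{iB}].
\]
Both diagonal blocks are invertible as Laurent series in $z$ whose coefficients are Laurent series in $u^{-1}$. Apply (M2) to the first block and use $(\pa+G/z)^{-1}=(u+G)^{-1}z$. On $M\otimes\cF^{\otimes d}$ we get
\[
\cdet Z=z^{-d}a(u)\cdet(1-K\tilde T(u)\tau),\qquad\tilde T(u)=1+\Xi(u+G)^{-1}\Pi.
\]
The Schur complement of the second block has entries
\[
\delta_{ij}\pa+\frac{e^0_{ji}}z+\sum_{\al\ge1}\frac{\tilde e^\al_{ji}+N_\al\delta_{ij}}{z-z_\al}.
\]
Hence also $\cdet Z=w\cdot w^{-1}z^{-d}\tilde\cE w=z^{-d}\tilde\cE w$.

{\em Step 2.} The entries of $\tilde T(u)$ commute with the diagonal $gl_d$. We claim that they act on $C_0(\cF^{\otimes d})$ as those of $T(u)$; compare \cite{KN}. Let $Y^j$ be the $j$-th column of $\Xi(u+G)^{-1}$. It transforms like $\xi^j$ under the diagonal generators $e^0_{ij}+e_{ij}$, and
\[
\sum_kY^k(u\delta_{kj}+e^0_{jk})=\xi^j.
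\]
Define $\bar Y^jf$ to be the class of $Y^j(v\otimes f)$, and apply the last equation to $v\otimes f$. The terms with $k>j$ vanish. For $k<j$ we have
\[
Y^ke^0_{jk}=(e^0_{jk}+e_{jk})Y^k-Y^j-Y^ke_{jk},
\]
and the first term on the right vanishes in the coinvariants. Since $\mu_j-j+1=-\theta_j$, we obtain
\[
\bar Y^j(u-\theta_j)=\xi^j+\sum_{k<j}\bar Y^ke_{jk}=\Big(1+\sum_{k<j}\bar Y^k\pi^k\Big)\xi^j .
\]
By induction on $j$ this gives $1+\sum_{k\le j}\bar Y^k\pi^k=L_1(u)\cdots L_j(u)$. The claim follows, and with it the theorem for $n=q=0$.

{\em Step 3.} In general, expand $\cT_k(u)$ in powers of $u^{-1}$ and write $A_k$ as a sum of permutations. Each coefficient becomes a combination of words in the $\xi^i$ and $\pi^j$, whose lower indices are contracted in pairs over the blocks $\mathbf I_\al$ according to the sign rule. A closed loop of indices contributes the superdimension $N_\al$. Move each contracted pair into adjacent positions, in the order $\xi\pi$. Every transposition produces at most one further word, which is shorter and of the same kind. By induction on length, the coefficient is a polynomial in the $\tilde e^\al_{ij}$ and the $N_\al$, and this computation involves the blocks only through the $N_\al$.

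So every coefficient of $a(u)\cD$ is the image of an element of
\[
U(gl_d)^{\otimes s}[N_1,\dots,N_s]
\]
that does not depend on the Fock space. The same is true of $\tilde\cE w$ by Lemma \ref{coinv}. For even blocks with all $N_\al\ge d$, the algebra $U(gl_d)^{\otimes s}$ acts faithfully, and the two elements agree by Steps 1 and 2. They therefore agree as polynomials in the $N_\al$.
\end{proof}

\subsection{Unitarity}
\begin{prop}\label{diag}
Under the conditions \eqref{unitary}, the coefficients of $\cE$ are simultaneously diagonalizable on $V^\bla[c]$ for every $\bla$.
\end{prop}
\begin{proof}
By \eqref{shift} we may add a large integer $r$ to all parts of all $\la^\al$. Then $V^\bla$ occurs in the Fock space with $m_\al=d$ and $n=p=q=0$. The space $\cH_c$ is now finite dimensional, $\xi_A^\dagger=\pi_A$, and $\theta_j+\bar\theta_j-c_j=\kappa$ is independent of $j$. By Theorem \ref{dual} it suffices to show that $\cB$ is closed under adjoints on $\cH_c$.

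Let $\rho_k$ be the $k$-th exterior power of the defining representation of $m\times m$ matrices, and put
\[
P^{k}_j=\sum_{A,B}\rho_k(E_{AB})\otimes\xi^j_A\pi^j_B,\qquad L^k_j(u)=1+\frac{P^k_j}{u-\theta_j}.
\]
The fusion of $L_j(u),\dots,L_j(u-k+1)$ to the exterior power is $L^k_j(u)$. To check this, take Grassmann variables $\gamma_A$ and set $\omega=\sum_A\gamma_A\xi_A$. Then $\omega^2=0$ and $\pi_B\omega=\omega\pi_B+\gamma_B$, and induction on $k$ gives
\[
\prod_{i=1}^k\Big(\gamma_{B_i}+\frac{\omega\pi_{B_i}}{u-i+1}\Big)
=\gamma_{B_1}\cdots\gamma_{B_k}+\frac1u\sum_i\gamma_{B_1}\cdots(\omega\pi_{B_i})\cdots\gamma_{B_k}.
\]
Thus $\cT_k(u)=\tr\,(\wedge^kK)L^k_1(u)\cdots L^k_d(u)$.

Take the adjoint of each matrix entry. Entries at different sites commute, so the order of the matrices is unchanged. The Hodge star carries $\rho_k(E_{AB})$ to $\delta_{AB}-\rho_{m-k}(E_{BA})$, and $\wedge^k\bar K$ to $\det\bar K\cdot\wedge^{m-k}K$. So $L^k_j(u)$ becomes
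\[
1+\frac{c_j-P_j^{m-k}}{\bar u-\bar\theta_j}
=\frac{\bar u-\bar\theta_j+c_j}{\bar u-\bar\theta_j}\,L_j^{m-k}(\kappa-\bar u).
\]
Hence $\cT_k(u)^\dagger$ is a scalar multiple of $\cT_{m-k}(\kappa-\bar u)$.
\end{proof}

\section{The spectrum of the Bethe algebra}\label{spectrum}

In this section we fix $\bla$ and write $V=V^\bla$. We first describe the candidates for the eigenvalues of $\cE$, and then show that each occurs exactly once.

\subsection{Fuchsian operators with apparent singularities}
Consider scalar operators $\cE=z^d(\pa^d+\sum_{k=1}^dG_k\pa^{d-k})$ with
\begin{equation}\label{fuchs}
G_k=\sum_{\al=0}^s\sum_{j=1}^k\frac{g^\al_{kj}}{(z-z_\al)^j},\qquad G_k=O(z^{-k})\ \text{ at }\infty .
\end{equation}
We require $\cE|_{z=0}=a(u)$ and the exponents \eqref{exponents} at $z_1,\dots,z_s$. This fixes all $g^\al_{kk}$. The condition at infinity expresses each $g^0_{kj}$ with $j<k$ as an affine function of the $g^\al_{ki}$, $\al\ge1$. Our operators therefore form an affine space with coordinates
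\[
g^\al_{kj},\qquad 1\le\al\le s,\quad1\le j<k\le d.
\]
We give $g^\al_{kj}$ the degree $k-j$.

With $t=z-z_\al$, write $t^dz^{-d}\cE=\sum_{l\ge0}t^lI_l(t\pa)$. The coefficients of $I_l$ have degree at most $l$, and their parts of degree $l$ involve only the $g^\al_{k,k-l}$. Try to construct a solution $t^{r^\al_i}(1+O(t))$ recursively, setting the coefficients at the later exponents equal to zero. At the exponent $r_j^\al$, $j>i$, the recursion meets an obstruction $F^\al_{ij}$. It is a polynomial of degree at most $r^\al_j-r^\al_i$. All solutions are meromorphic at $z_\al$ if and only if all $F^\al_{ij}$ vanish.

Let $\cO=\C[g^\al_{kj}]/(F^\al_{ij})$ and $\Op^\bla_a=\operatorname{Spec}\cO$. For a monic polynomial $b$ of degree $d$, let $\Op^\bla_{a,b}$ be the closed subscheme defined by $\cE|_{z=\infty}=b(u)$. Its points are the Fuchsian operators with the given exponents at $0,\infty,z_1,\dots,z_s$ and with trivial monodromy at $z_1,\dots,z_s$.

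The part $\bar F^\al_{ij}$ of $F^\al_{ij}$ of degree $r_j^\al-r_i^\al$ is the corresponding obstruction for the model operator
\begin{equation}\label{model}
\pa^d+\sum_{1\le j\le k\le d}g^\al_{kj}\,t^{-j}\pa^{d-k}.
\end{equation}
Put $\bar\cO=\C[g^\al_{kj}]/(\bar F^\al_{ij})$ and $h_\al=\sum_{i<j}(\la^\al_i-\la^\al_j)$.

\begin{lem}\label{ci}
The algebra $\bar\cO$ is a graded complete intersection of dimension $\dim V$. Its socle is one-dimensional and is its component of degree $\sum_\al h_\al$.
\end{lem}
\begin{proof}
Variables with different $\al$ do not interact, so we fix $\al$ and omit it. There are $\binom d2$ variables, with degrees $j-i$ for $i<j$. There are $\binom d2$ equations, with degrees $\la_i-\la_j+j-i$. Suppose we know that the only common zero is the origin. Then the equations form a regular sequence, the dimension is
\[
\prod_{i<j}\frac{\la_i-\la_j+j-i}{j-i}=\dim V^\la,
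\]
and the socle is one-dimensional of top degree $h$.

So assume that \eqref{model} has $d$ independent solutions in $\C((t))$. Conjugation by a power of $t$ preserves the form \eqref{model} and the property of being homogeneous in $t$. We may therefore assume that all exponents are negative. The Laplace transform $\phi\mapsto\operatorname{Res}_{t=0}e^{-wt}\phi\,dt$ then gives a $d$-dimensional space $X\subset\C[w]$ annihilated by
\[
(-\pa_w)^dw^d+\sum g_{kj}(-\pa_w)^{d-j}w^{d-k}.
\]
This operator has order $d$ and leading coefficient $\pm w^d$. Hence the Wronskian of $X$ vanishes only at $0$, and its degree equals its order of vanishing there. It follows that the sum of the degrees occurring in $X$ equals the sum of the orders of vanishing at $0$ occurring in $X$. This forces $X$ to be spanned by monomials. The operator is then homogeneous, that is, $g_{kj}=0$ for $j<k$.
\end{proof}

\subsection{A cyclic module}
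The Gaudin operator \eqref{gaudin} on $M\otimes V$ has the form \eqref{fuchs}, with commuting operators as coefficients. These operators satisfy $F^\al_{ij}=0$. Indeed, $F^\al_{ij}$ is a polynomial in the Laurent coefficients of $\cE$ at $z_\al$, and so is an element of $U(gl_d)\otimes\operatorname{End}V$. By Theorem \ref{known} it vanishes on $V^\nu\otimes V$ for all generalized partitions $\nu$, and the $V^\nu$ separate the elements of $U(gl_d)$. Thus $C_0(V)$ and $C_1(V)$ are $\cO$-modules.

\begin{thm}\label{cyclic}
For all $\theta$ and all twists, $C_1(V)$ is a free $\cO$-module of rank one.
\end{thm}
\begin{proof}
A term of $G_k$ containing $l$ factors $e^0$ has a pole of order at most $k-l$ at $z_\al$. So $g^\al_{kj}$ has degree at most $k-j$ in $e^0$. By Lemma \ref{coinv} it raises the height on $C_1(V)$ by at most $k-j$. Let $\bar g^\al_{kj}$ be its component that raises the height by exactly $k-j$. Taking top components in the relations of $\cO$, we see that the $\bar g^\al_{kj}$ define a graded action of $\bar\cO$ on $V$.

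Up to a scalar summand, the part of $g^\al_{21}$ involving $e^0$ is $-z_\al^{-1}\sum_{i,j}e^0_{ij}e^\al_{ji}$. Hence
\[
\bar g^\al_{21}=-z_\al^{-1}\sum_je^\al_{j,j+1},
\]
a principal nilpotent element acting on $V^{\la^\al}$. Let $w_0\in V$ be the tensor product of the lowest weight vectors. By the representation theory of the principal $sl_2$,
\[
\prod_\al(\bar g^\al_{21})^{h_\al}w_0\ne0.
\]
By Lemma \ref{ci}, the socle of $\bar\cO$ therefore does not annihilate $w_0$. Every non-zero ideal contains the socle, so the map $\bar\cO\to V$, $f\mapsto fw_0$, is injective. The dimensions agree, so it is bijective.

Induction on the height now gives $\cO w_0=C_1(V)$. Finally, $\operatorname{gr}\cO$ is a quotient of $\bar\cO$, so $\dim\cO\le\dim V$.
\end{proof}

\subsection{Completeness}
\begin{thm}\label{main}
Suppose that the chain is unitary.
\begin{itemize}
\item[(1)] The transfer matrices are simultaneously diagonalizable on $\cH_c$, and every joint eigenspace is an irreducible $\fg_K$-module.
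\item[(2)] Suppose also that the chain is non-resonant. For every $\bla$, the scheme $\Op^\bla_{a,b_c}$ is reduced and has exactly $\dim V^\bla[c]$ points. If $\bla$ occurs in \eqref{decomp}, these points correspond bijectively to the joint eigenspaces isomorphic to $W^\bla$. The eigenvalue of $\cD$ attached to a point $\cE$ is given by \eqref{dualeq}.
\end{itemize}
\end{thm}
\begin{proof}
Decompose $C_1(V)\cong\cO$ into generalized eigenspaces for the coefficients of $\cE|_{z=\infty}$. Let $\cO_c$ be the summand belonging to $b_c$. By Lemma \ref{coinv}, the vectors of height at least $h$ form a submodule of $C_1(V)$ for each $h$. The successive quotients are sums of the weight spaces $V[c']$ of $C_0(V)$. By \eqref{limits}, the module $\cO_c$ is filtered by those $V[c']$ with $b_{c'}=b_c$, and the ones of least height are quotients of $\cO_c$.

The equality $b_{c'}=b_c$ means that $\theta_j-c'_j=\theta_{\sigma(j)}-c_{\sigma(j)}$ for some permutation $\sigma$. Using \eqref{unitary} we find
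\begin{equation}\label{cprime}
c'_j=\tfrac12(c_j+c_{\sigma(j)}),\qquad\theta_j-\theta_{\sigma(j)}\in\Z.
\end{equation}

In the non-resonant case \eqref{cprime} gives $\theta_j=\theta_{\sigma(j)}$, hence $c_j=c_{\sigma(j)}$ and $c'=c$. So $\cO_c\cong V[c]$ as $\cO$-modules. On this module $\cE|_{z=\infty}$ equals $b_c$. Therefore $\cO_c$ is the coordinate ring of $\Op^\bla_{a,b_c}$, and $V[c]$ is its regular representation. By Proposition \ref{diag} this representation is diagonalizable. Thus $\cO_c$ is a product of $\dim V[c]$ copies of $\C$, and each point of $\Op^\bla_{a,b_c}$ is the eigenvalue of $\cE$ on exactly one line of $V[c]$.

Next consider an arbitrary unitary chain with $c_1\le\dots\le c_d$. By \eqref{cprime}, every $c'\ne c$ that occurs has greater height than $c$. So $V[c]$ is a quotient of $\cO_c$. It is cyclic and diagonalizable, and hence its joint eigenspaces are lines.

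For the remaining orderings, take $f\in\C[g^\al_{kj}]$. Its characteristic polynomial on $V[c]$ depends continuously on $\theta$. For non-resonant unitary $\theta$ it is determined by $a$ and $b_c$, so it does not change when the pairs $(\theta_j,c_j)$ are permuted. Such $\theta$ are dense among the unitary ones, so the same symmetry holds for all unitary $\theta$. Choosing $f$ with distinct eigenvalues for the increasing ordering, we conclude that the joint eigenspaces in $V[c]$ are always lines.

Finally, the eigenvalue of $\cD$ determines that of $\cE$ by \eqref{dualeq}, and the latter determines $\bla$ by \eqref{exponents}. The theorem follows from \eqref{decomp}.
\end{proof}

\section{The $Q$-system and the Bethe equations}\label{bethe}

We now translate Theorem \ref{main} into the language of $Q$-functions. In this section the chain is untwisted, $c=0$, and the $\theta_j$ are purely imaginary. It is then unitary and non-resonant, and $b_c=a$. Chains with equal non-zero charges reduce to this case by \eqref{shift}.

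Let $\la$ have sum zero, with $k$ positive and $l$ negative parts. A {\em pair of type $\la$} consists of two subspaces $X^\pm\subset\C[u]$ with bases $f_1,\dots,f_k$ and $g_1,\dots,g_l$ of degrees
\begin{equation}\label{degrees}
\deg f_i=\la_{k+1-i}+i-1,\qquad\deg g_i=-\la_{d-l+i}+i-1.
\end{equation}
Let $D_+$ be the polynomial of degree $k$ in $\tau$, with rational coefficients and constant term $1$, that annihilates $X^+$. Let $D_-$ be the analogous polynomial of degree $l$ in $\tau^{-1}$ for $X^-$. Denote by $D\mapsto D^t$ the anti-automorphism that fixes $u$ and inverts $\tau$. We say that the pair {\em solves the $Q$-system} if
\begin{itemize}
\item[(Q1)] $\det\big(f_i(u-j+1)\big)_{i,j=1}^k$ and $\det\big(g_i(u+j)\big)_{i,j=1}^l$ are proportional;
\item[(Q2)] the operator $\cP=D_-^t\,a(u)\,D_+$ has polynomial coefficients.
\end{itemize}
By Cramer's rule, (Q1) is equivalent to the statement that the top term of $\cP$ is $(-1)^{k+l}\tau^la(u)\tau^k$.

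\begin{thm}\label{Qsystem}
The relation $\cP=(1-z)^l\cE(1-z)^k$ is a bijection between $\Op^\la_{a,a}$ and the solutions of the $Q$-system of type $\la$. In particular there are exactly $\dim V^\la[0]$ solutions. If $W^\la$ occurs in $\cF^{\otimes d}$, they label the joint eigenspaces in $\cF_0^{\otimes d}$ isomorphic to $W^\la$, and the eigenvalues are given by
\[
a(u)\cD=(1-\tau)^{p-q-l}\,\cP\,(1-\tau)^{m-n-k}.
\]
\end{thm}
\begin{proof}
Put $t=1-z$ and $\delta=d-k-l$. The map $\phi\mapsto\operatorname{Res}_{z=1}\phi\,z^{-u-1}dz$ identifies $\C((t))/\C[[t]]$ with $\C[u]$, compatibly with the actions of $u$ and $\tau$. A pole of order $i+1$ gives a polynomial of degree $i$. The linear forms on $\C[[t]]$ that depend on finitely many coefficients are $\phi\mapsto(g(u)\phi)|_{t=0}$ with $g\in\C[u]$.

{\em Step 1.} Let $\cP$ be any polynomial in $u$ and $\tau$ such that
\begin{equation}\label{indicial}
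\cP\, t^\nu=t^{\nu-\delta}(I(\nu)+O(t))
\end{equation}
with a non-zero polynomial $I$. Let $X^+(\cP)$ and $X^-(\cP)$ be the kernels of $\cP$ and $\cP^t$ in $\C[u]$. A polynomial $g$ lies in $X^-(\cP)$ if and only if $g(u)\cP=(1-\tau)B_g$ for some operator $B_g$ with polynomial coefficients. Equivalently, the linear form given by $g$ vanishes on $\cP\C[[t]]$. We record three facts.
\begin{itemize}
\item[(a)] $I$ vanishes at $0,\dots,\delta-1$, at $-1-\deg f$ for $0\ne f\in X^+(\cP)$, and at $\delta+\deg g$ for $0\ne g\in X^-(\cP)$.
\item[(b)] The kernel of $\cP$ in $\C[[t]]$ has dimension $\delta+\dim X^-(\cP)$.
\item[(c)] An element $f\in X^+(\cP)$ is the principal part of a solution in $\C((t))$ if and only if $B_gf=0$ for all $g\in X^-(\cP)$.
\end{itemize}
Fact (a) follows by looking at leading terms. For large $\nu$, the operator $\cP$ maps $t^\nu\C[[t]]$ bijectively onto $t^{\nu-\delta}\C[[t]]$. So it has index $\delta$ on $\C[[t]]$ and its cokernel is dual to $X^-(\cP)$, which gives (b). For (c), let $\phi$ have principal part $f$, so that $\cP\phi\in\C[[t]]$. Then $\cP\phi\in\cP\C[[t]]$ exactly when $g(u)\cP\phi=tB_g\phi$ vanishes at $t=0$ for all $g\in X^-(\cP)$. This means that $B_g\phi\in\C[[t]]$, that is, $B_gf=0$.

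{\em Step 2.} Let $\cE\in\Op^\la_{a,a}$ and $\cP=t^l\cE t^k$. Apply Theorems \ref{dual} and \ref{main} to the Fock space with $m=k$, $p=l$ and $n=q=0$. They show that $\cP$ is an eigenvalue of $a(u)\cD$, and so is a polynomial of degree $k+l$ in $\tau$. Its constant term is $a(u)$ and its top term is $(-1)^{k+l}\tau^la(u)\tau^k$.

The operator $\cP$ satisfies \eqref{indicial}, the roots of $I$ being $j-1-\la_j-k$. It has $d$ Laurent series solutions. Exactly $k$ of the roots are negative, and exactly $l$ are at least $\delta$. By (a) and (b), the spaces $X^\pm=X^\pm(\cP)$ form a pair of type $\la$, and every element of $X^+$ lifts to a solution.

Divide on the right to get $\cP=\cP'D_+$. By (c), each $B_g$ is also right divisible by $D_+$. So $g\cP'$ is left divisible by $1-\tau$, which says that $(\cP')^tg=0$. Comparison of constant terms gives $(\cP')^t=a(u)D_-$. Thus (Q1) and (Q2) hold.

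{\em Step 3.} Conversely, let $(X^+,X^-)$ solve the $Q$-system. The operators $D_+$ and $D_-^t$ are products of factors $1-\beta(u)\tau$ with $\beta=1+O(u^{-1})$; see \eqref{factor} below. Give $u$ degree $1$ and $t$ degree $-1$. Each factor then has degree at most $-1$, so
\[
\cP=\sum_{i=0}^{k+l}p_i(u)t^i,\qquad\deg p_i\le\delta+i.
\]
By (Q1), $p_{k+l}=a(u-l)$. As a differential operator, $\cP$ therefore has order $d$ and leading coefficient $z^dt^{k+l}$. It is Fuchsian, and it satisfies \eqref{indicial} with $\deg I=d$. The operator $\cE=t^{-l}\cP t^{-k}$ has the form \eqref{fuchs} and equals $a(u)$ at $0$ and at $\infty$.

We have $X^\pm\subset X^\pm(\cP)$, so (a) and \eqref{degrees} supply all $d$ roots of $I$. Hence $X^\pm=X^\pm(\cP)$, and $\cE$ has the exponents \eqref{exponents}. By (b) there are $d-k$ solutions in $\C[[t]]$. For $g\in X^-$ the operator $gD_-^t$ is left divisible by $1-\tau$, so $B_g$ is right divisible by $D_+$. By (c) there are $k$ further Laurent series solutions. Thus $\cE\in\Op^\la_{a,a}$.

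The two constructions are inverse to each other. The remaining assertions follow from Theorems \ref{dual} and \ref{main}.
\end{proof}

\begin{rem}
Let $Q_h=\det(f_i(u-j+1))_{i,j\le h}$ for $0\le h\le k$, and $Q_{k+l-h}=\det(g_i(u+j))_{i,j\le h}$ for $0\le h\le l$, normalized to be monic. By (Q1) the two definitions of $Q_k$ agree. Factoring $D_\pm$ along the given bases, we get
\begin{equation}\label{factor}
\cP=(1-\beta_{k+l}\tau)\cdots(1-\beta_{k+1}\tau)\,a(u)\,(1-\beta_k\tau)\cdots(1-\beta_1\tau),
\end{equation}
where
\[
\beta_h=\frac{Q_h(u)\,Q_{h-1}(u-2)}{Q_h(u-1)\,Q_{h-1}(u-1)}.
\]
Let $w$ be a simple root of $Q_h$ that is a root of no other $Q_j$. Put $a_h=a(w+1)$ for $h\le k$ and $a_h=a(w)$ for $h>k$. The coefficient of $\tau$ in $\cP$ has no pole at $w+1$ if and only if
\begin{multline*}
a_h\,Q_{h-1}(w-1)\,Q_h(w+1)\,Q_{h+1}(w)\\
+a_{h+1}\,Q_{h-1}(w)\,Q_h(w-1)\,Q_{h+1}(w+1)=0.
\end{multline*}
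These are the nested Bethe equations, with momentum-carrying polynomial $Q_k$. Theorem \ref{Qsystem} says which of their solutions, singular ones included, describe states. Our $Q$-system uses the two bosonic halves of the weight $\la$. We do not carry out the fermionic transformations that lead to the gradings of \cite{BS,MV}.
\end{rem}

\section{The one-loop dilatation operator}\label{dilatation}

We finally specialize to the untwisted homogeneous chain, with $c=0$ and $\theta=0$. By Theorem \ref{howe}, $\cF_0\otimes\cF_0$ is a multiplicity free sum of modules $W^{(J,-J)}$. Here $J$ is the spin of the dual $sl_2$. Let $J_i$ be this spin for the sites $i$ and $i+1$, read modulo $d$. The Hamiltonian is
\[
H=\sum_{i=1}^dh(J_i),\qquad h(J)=1+\frac12+\dots+\frac1J .
\]
Let $U$ be the graded cyclic shift that moves site $i$ to site $i-1$. It is the action of a permutation matrix in $GL_d$. So both $H$ and $U$ act on the factors $V^\la[0]$ of \eqref{decomp}, independently of the choice of Fock space.

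Let $\cE\in\Op^\la_{a,a}$, where now $a(u)=u^d$. It has unique solutions of the form
\[
\phi_0(z)\quad\text{and}\quad\phi_0(z)\log z+\phi_1(z),\qquad\phi_0(0)=1,\quad\phi_1(0)=0,
\]
with $\phi_0,\phi_1$ holomorphic at $0$. The monodromy at $1$ is trivial and the exponents at $\infty$ are zero. Hence $\phi_0$ and $\phi_1$ are rational and regular at $\infty$. Their only possible pole is at $1$, of order at most $\la_1$.

\begin{thm}\label{energy}
On the joint eigenspace labelled by $\cE$, the operators $U$ and $H$ act by the scalars
\[
U=\phi_0(\infty),\qquad H=-\frac{\phi_1(\infty)}{2\,\phi_0(\infty)}.
\]
\end{thm}
\begin{proof}
Choose an even integer $r\ge\max(\la_1,1)$. We work in the Fock space with $p=d$ and $m=n=q=0$, with charge $-r$ at every site, keeping $\theta=0$. It contains $V^\la\otimes\det^{-r}$, and this twist changes neither $H$ nor $U$. Write $\cD^{-1}=\sum_k\cS_k(u)\tau^k$. We compute $\cS_r(\nu+r)$ modulo $\nu^2$ in two ways.

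Each site is $S^r\V^*$, twisted by a character, and $L_j(u)=(u-1-P)/u$. Here $P$ is the sum of the transpositions of the auxiliary factor with the $r$ factors of the site. By (M3),
\[
\cS_r(\nu+r)=\tr_{S^r\V^*}R_1(\nu)\cdots R_d(\nu),
\]
where $R_j(\nu)$ is the restriction of $L_j(\nu+r)_{(1)}\cdots L_j(\nu+1)_{(r)}$ to symmetric tensors. Number the factors of the site $1,\dots,r$ and the auxiliary ones $r+1,\dots,2r$. In terms of the Jucys--Murphy elements $X_i$,
\[
R_j(\nu)=\prod_{i=1}^r\frac{\nu+r-1-X_{r+i}}{\nu+i}.
\]
On the component of $S^r\V^*\otimes S^r\V^*$ of shape $(r+J,r-J)$, the $X_{r+i}$ contribute the contents $r,\dots,r+J-1$ and $-1,\dots,r-J-2$. So $R_j(\nu)$ acts there by
\[
\prod_{i=1}^J\frac{\nu-i}{\nu+i}=(-1)^J\big(1-2\nu h(J)\big)+O(\nu^2),
\]
which is the $R$-matrix of \cite{KRS}. Since $r$ is even, $(-1)^J$ is the flip of the two factors. Taking the trace, we obtain
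\begin{equation}\label{first}
\cS_r(\nu+r)=U(1-2\nu H)+O(\nu^2).
\end{equation}

On the other hand, on the eigenspace labelled by $\cE$, formulas \eqref{dualeq} and \eqref{shift} give $u^d\cD=(1-z)^{d+r}\cE(1-z)^{-r}$. The series
\[
\Psi=\cD^{-1}z^\nu=\sum_k\cS_k(\nu+k)z^{\nu+k}
\]
has coefficients regular at $\nu=0$, and it satisfies $\cE(1-z)^{-r}\Psi=O(\nu^d)$. As $d\ge2$, it follows that
\[
\Psi=z^\nu(1-z)^r(\phi_0+\nu\phi_1)+O(\nu^2).
\]
The function $(1-z)^r\phi_i$ is a polynomial of degree at most $r$, and its coefficient of $z^r$ is $\phi_i(\infty)$. Hence $\cS_r(\nu+r)=\phi_0(\infty)+\nu\phi_1(\infty)+O(\nu^2)$. Comparison with \eqref{first} finishes the proof.
\end{proof}

Now let $m=n=p=q=2$. By \cite{B}, the single-trace operators of length $d$ in planar $\mathcal N=4$ super Yang--Mills theory are the $U$-invariant vectors in $\cF_0^{\otimes d}$. The one-loop dilatation operator is $\frac{g_{YM}^2N_c}{4\pi^2}H$, where $N_c$ is the number of colours.

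\begin{cor}
Let $\la$ be a generalized partition of length $d$ with sum zero, $\la_3\le2$ and $\la_{d-2}\ge-2$. The single-trace operators of length $d$ and type $W^\la$ decompose canonically into irreducible multiplets. These are in bijection with the monic Fuchsian operators of order $d$ such that
\begin{itemize}
\item[(i)] the singular points lie in $\{0,1,\infty\}$, and all exponents at $0$ and $\infty$ are zero;
\item[(ii)] the exponents at $1$ are $j-1-\la_j$, and the monodromy at $1$ is trivial;
\item[(iii)] $\phi_0(\infty)=1$.
\end{itemize}
The one-loop anomalous dimension of such a multiplet is $-\frac{g_{YM}^2N_c}{8\pi^2}\phi_1(\infty)$.
\end{cor}

\begin{rem}
For $d=2$ and $\la=(2,-2)$ the unique operator is $\cE=(z\pa)^2-6z/(1-z)^2$. With $\sigma=(1+z)/(1-z)$ we find $\phi_0=(3\sigma^2-1)/2$ and $\phi_1=3\sigma-3\phi_0$. So $U=1$ and $H=3$, which is the known anomalous dimension $3g_{YM}^2N_c/4\pi^2$ of the Konishi multiplet.
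\end{rem}

\begin{rem}
The sites of our chains are the modules $\cF_c$. Other unitarizable site modules, in particular those with non-integral highest weight, are not treated here. For resonant chains we have proved that the spectrum is simple, but we have not singled out its points among the Fuchsian operators with the given exponents.
\end{rem}

\end{document}
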